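\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\h}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
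\newcommand{\eu}{\mathrm{eu}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tP}{\widetilde P}

\title[On Symplectic Leaves of Calogero--Moser Varieties]{On Symplectic Leaves of\\ Calogero--Moser Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By reduction to parabolic subgroups, we prove that the normalisation of the closure of a symplectic leaf of a Calogero--Moser variety is again a Calogero--Moser variety. This holds for every finite symplectic group and every parameter.

The same is true for the leaves of the fixed locus of a finite group of linear automorphisms. For complex reflection groups this settles a conjecture of Bonnaf\'e, with the relative group taken to be the stabilizer of a cuspidal pair.

For a regular automorphism we also compute the new parameter, and we determine the Calogero--Moser families on the largest component of the fixed locus, confirming a second conjecture of Bonnaf\'e.
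\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Etingof and Ginzburg \cite{EG02} attached to a finite group \(G\leq\Sp(V)\) a family of Poisson deformations \(X_c(V,G)\) of the quotient \(V/G\), now called Calogero--Moser varieties. Their geometry governs both the representations of symplectic reflection algebras at \(t=0\) and the birational geometry of \(V/G\). Brown and Gordon \cite{BG03} showed that \(X_c(V,G)\) has finitely many symplectic leaves. By work of Martino \cite{Mar05}, Bellamy \cite{Bel11} and Losev \cite{Los12}, the leaves are labelled by the conjugacy classes of \emph{cuspidal pairs} \((P,p)\). Here \(P\) is a parabolic subgroup of \(G\), so that \(V=V^P\oplus V_P\), and \(p\) is a zero-dimensional leaf of \(X_c(V_P,P)\).

For \(c=0\), the closure of a leaf need not be normal, but its normalisation is again a linear quotient, namely \(V^P/N_G(P)\). One may ask whether this persists for all \(c\). For complex reflection groups it was conjectured by Bonnaf\'e \cite[Conjecture B]{Bon23}, in a form which includes the leaves of fixed loci of automorphisms and which develops the fixed point conjecture of Bonnaf\'e and Rouquier \cite{BR17}.

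The cases of the conjecture known to us are the examples in \cite{Bon23}, fixed points of roots of unity in smooth Calogero--Moser varieties \cite{BM21}, the groups \(G(\ell,1,n)\) \cite{Mak22}, and leaves for wreath products \cite{BMS25}. They rest on quiver varieties or on explicit equations. We give a uniform proof for all groups.

\begin{theorem}
\label{thm:main}
Let \(G\leq\Sp(V)\) be finite and let \(\cL\) be the leaf of \(X_c(V,G)\) labelled by \((P,p)\). Let \(N_G(P,p)\) be the stabilizer of this pair and put \(N=N_G(P,p)/P\). Then there is a parameter \(c'\) such that the normalisation of \(\overline\cL\) is isomorphic to \(X_{c'}(V^P,N)\) as a Poisson variety.
\end{theorem}

Our proof uses a reduction to parabolic subgroups, as does the paper of Bellamy, Schmitt and Thiel \cite{BST23}. They prove that parabolic subgroups of symplectic reflection groups are symplectic reflection groups, and they study \(V/G\) one parabolic subgroup at a time. At a general point of a component of the singular locus, they use Luna's slice theorem to replace \(V/G\) by \(V^P\times V_P/P\) and the component by \(V^P\) times a point.

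In Section~\ref{sec:proof} we apply a similar reduction to the total space of the degeneration of \(\overline\cL\) into \(V/G\), using Losev's form of the slice theorem. After normalising the total space, this identifies the special fibre with \(V^P/N\) away from codimension two; see Proposition~\ref{prop:local}. The main point is that the special fibre is normal, which we deduce from inversion of adjunction in Proposition~\ref{prop:normal}. The classification of Poisson deformations then supplies \(c'\). The labelling of the leaves is constructed along the way.

\begin{remark}
Theorem~\ref{thm:main} has a model in Lie theory: Losev \cite{Los22} realises the algebra of functions on a coadjoint orbit as a filtered deformation of that on a cover of a nilpotent orbit.
\end{remark}

Now let \(W\leq\GL(\h)\) be a complex reflection group, acting on \(V=\h\oplus\h^*\). Then \(X_c(V,W)\) carries a Hamiltonian action of \(\C^\times\). Let \(\tau\in\GL(\h)\) be an element of finite order which normalises \(W\) and fixes \(c\). As \(W\) acts trivially on \(X_c(V,W)\), we may choose \(\tau\) in its coset \(W\tau\) so that \(\dim\h^\tau\) is maximal. Let \(W_\tau\) be the setwise stabilizer of \(\h^\tau\) in \(W\) modulo the pointwise stabilizer. A \emph{\(\tau\)-cuspidal pair} \((P,p)\) consists of the stabilizer \(P\leq W\) of a vector of \(\h^\tau\) and a zero-dimensional leaf \(p\) of \(X_c(V_P,P)^\tau\).

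\begin{theorem}
\label{thm:fix}
The leaves of \(X_c(V,W)^\tau\) are in bijection with the \(W_\tau\)-orbits of \(\tau\)-cuspidal pairs, in such a way that the following holds. Let \(\cL\) correspond to \((P,p)\), let \(E=(\h^P)^\tau\), and let \(N\leq\GL(E)\) be the group induced by the stabilizer of \((P,p)\) in \(W_\tau\). Then, for some parameter \(c'\), there is a \(\C^\times\)-equivariant Poisson isomorphism between the normalisation of \(\overline\cL\) and \(X_{c'}(E\oplus E^*,N)\).
\end{theorem}

A parametrisation by these pairs is \cite[Theorem A]{Bon23}, and the isomorphism is Bonnaf\'e's conjecture. See Corollary~\ref{cor:fix} for the proof. The conjecture has to be read with the stabilizer of the pair: Section~\ref{subsec:ex} shows that it can fail for the full normaliser of \(P\).

The element \(\tau\) is \emph{regular} if some vector of \(\h^\tau\) has trivial stabilizer in \(W\). In this case the pair with \(P=1\) gives a finite map
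\[\iota\colon X_{c'}(V^\tau,W_\tau)\to X_c(V,W)^\tau,\]
whose image is the unique component of maximal dimension. Every irreducible character \(\chi\) of \(W\) determines a \(\C^\times\)-fixed point \(q_\chi\) of \(X_c(V,W)\), and the fibres of \(\chi\mapsto q_\chi\) are the Calogero--Moser families. Set \(m_\chi=|\tilde\chi(\tau)|^2\) if \(\chi\) extends to a character \(\tilde\chi\) of \(\langle W,\tau\rangle\), and \(m_\chi=0\) otherwise.

\begin{theorem}
\label{thm:regintro}
Let \(\tau\) be regular and let \(q\in X_c(V,W)^\tau\) be fixed by \(\C^\times\). Then
\[\sum_{\chi\,:\,q_\chi=q}m_\chi=\sum_{\psi\,:\,\iota(q_\psi)=q}\psi(1)^2,\]
where \(\chi\) and \(\psi\) run over the irreducible characters of \(W\) and \(W_\tau\). In particular, \(q\) lies on the component of maximal dimension if and only if \(m_\chi\neq0\) for some \(\chi\) in its family.
\end{theorem}

Bonnaf\'e \cite{Bon21} proved the ``if'' part, conjectured the converse, and predicted an identity of this form. The proof is in Section~\ref{sec:reg}.

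For regular \(\tau\), Theorem~\ref{thm:param} computes \(c'\) from the character tables of parabolic subgroups. For a general leaf we prove only that \(c'\) exists. We do not address whether it depends linearly on \(c\).

\section{Preliminaries}

Let \((V,\omega)\) be a complex symplectic vector space and \(G\leq\Sp(V)\) a finite group. We do not assume that \(G\) is generated by symplectic reflections. A \emph{parameter} is a conjugation invariant function \(c\) on the set of symplectic reflections of \(G\). We use the same letter for its restriction to a subgroup. The algebra \(H_{t,c}\) is the quotient of \(T(V^*)\rtimes G\) by the relations
\[[x,y]=t\,\omega(x,y)+\sum_s c(s)\,\omega_s(x,y)\,s\qquad(x,y\in V^*),\]
where \(\omega_s\) equals \(\omega\) on the image of \(1-s\) and has radical \(\ker(1-s)\).

Let \(Z_c\) be the centre of \(H_{0,c}\) and \(X_c=X_c(V,G)=\Spec Z_c\). By \cite[Section 3]{EG02}, we have \(Z_c\cong eH_{0,c}e\), where \(e\) is the trivial idempotent of \(G\). Placing \(V^*\) in degree one gives a filtration \(F\) with \(\gr Z_c=\C[V]^G\). The deformation in the direction of \(t\) induces a Poisson bracket on \(Z_c\), which lowers the degree by two.

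The variety \(X_c\) has finitely many symplectic leaves, and they are smooth, irreducible and locally closed \cite[Theorem 7.8]{BG03}. The closure of a leaf is a Poisson subvariety. The rank of the bracket at a point is the dimension of the leaf through it.

We write \(\cX=\cX_c(V,G)\) for the spectrum of the Rees algebra \(\bigoplus_i u^iF_iZ_c\), where \(\deg u=1\). The fibre of \(\cX\to\mathbb A^1\) over \(u\) is \(X_{u^2c}\), and the bracket on \(\cX\) is \(\C[u]\)-linear of degree \(-2\). The grading defines an action of \(\Gm\). It identifies \(\{u\neq0\}\) with \(X_c\times\Gm\) and preserves the rank of the bracket.

A \emph{parabolic subgroup} is the stabilizer \(P=G_b\) of a vector \(b\in V\). The invariant complement \(V_P\) of \(V^P\) is symplectic and orthogonal to \(V^P\) \cite[Lemma 2.1]{BST23}. Hence
\[\cX_c(V,P)=V^P\times\cX_c(V_P,P).\]
Let \(V^P_\reg\) be the set of vectors with stabilizer \(P\). The group \(N_G(P)/P\) acts freely on it. The quotients \(S_P=V^P_\reg/N_G(P)\) are the leaves of \(V/G\) \cite[Proposition 7.4]{BG03}. We write \(C_P\) for the finite \(N_G(P)\)-set of zero-dimensional leaves of \(X_c(V_P,P)\).

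The map \(\pi\colon V/P\to V/G\) is \'etale at \(b\). We put \(\bar b=\pi(b)\), and regard \(b\) and \(\bar b\) as points of the special fibres of \(\cX_c(V,P)\) and \(\cX\).

\begin{definition}
A \emph{chart} at \(b\) is a Poisson isomorphism over \(\C[[u]]\), from the formal neighbourhood of \(b\) in \(\cX_c(V,P)\) to that of \(\bar b\) in \(\cX\), which reduces to \(\pi\) modulo \(u\).
\end{definition}

We need three results from the literature.

\begin{theorem}[{Losev \cite[Theorem 1.2.1]{Los12}}]
\label{thm:slice}
There is a chart at every \(b\in V\).
\end{theorem}

Losev identifies the completion at \(\bar b\) of the symplectic reflection algebra of \(G\), with \(t\) and \(c\) as variables, with a matrix algebra over the corresponding completion for \(P\). His isomorphism lifts the standard one at \(t=c=0\). The statement above follows by taking centres at \(t=0\) and specialising the parameter to \(u^2c\). For rational Cherednik algebras the isomorphism is due to Bezrukavnikov and Etingof \cite{BE09}.

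\begin{theorem}[{Namikawa \cite{Nam11}, Bellamy \cite{Bel16}}]
\label{thm:def}
Let \(R\) be a finitely generated, non-negatively graded, flat Poisson \(\C[u]\)-algebra with bracket of degree \(-2\). Then every graded Poisson isomorphism \(R/uR\cong\C[V]^G\) lifts to a graded Poisson \(\C[u]\)-isomorphism \(R\cong\C[\cX_c(V,G)]\) for some parameter \(c\).
\end{theorem}

Indeed, \(R\) is pulled back from Namikawa's universal graded Poisson deformation; see also \cite[Section 2]{Los22}. Bellamy proves that the classifying map of the Calogero--Moser family is surjective, as Ginzburg and Kaledin had conjectured.

\begin{theorem}[{Koll\'ar, Shokurov; see \cite[Theorems 4.9 and 4.16]{Kol13}}]
\label{thm:adj}
Let \(\cY\) be a normal variety and \(Y\subset\cY\) a reduced divisor such that \(K_\cY+Y\) is Cartier. Suppose that \(\cY\) and \(Y\) are smooth at all points of \(Y\) outside a closed subset of codimension at least two in \(Y\). If the normalisation of \(Y\) has quotient singularities, then \(Y\) is normal.
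\end{theorem}

This is a special case of inversion of adjunction. The smoothness assumption makes the different zero, and quotient singularities are klt. So \((\cY,Y)\) is plt near \(Y\), which forces \(Y\) to be normal.

The charts at \(b\) form a torsor under the group \(\cU\) of Poisson \(\C[[u]]\)-automorphisms of the complete local ring of \(\cX_c(V,P)\) at \(b\) which are the identity modulo \(u\).

\begin{lemma}
\label{lem:unip}
\begin{enumerate}[(i)]
\item Every action of \(\cU\) on a finite set is trivial.
\item Let a finite group act on the formal neighbourhoods of \(b\) and \(\bar b\) by Poisson automorphisms fixing \(u\), so that \(\pi\) is equivariant. Then there is an equivariant chart.
\end{enumerate}
\end{lemma}
\begin{proof}
The logarithm converges \(u\)-adically. It identifies \(\cU\) with the vector space of \(\C[[u]]\)-linear Poisson derivations that vanish modulo \(u\). So every element of \(\cU\) has roots of all orders, and \(\cU\) has no non-trivial finite quotient. This proves (i).

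Let \(\cU_k\) consist of the elements that are the identity modulo \(u^k\). Then \(\cU_k/\cU_{k+1}\) is a vector space and \(\cU=\varprojlim\cU/\cU_k\). Suppose that the class of a chart \(\theta\) modulo \(\cU_k\) is invariant, as is the case for \(k=1\). The finite group acts by affine maps on \(\theta\cU_k/\cU_{k+1}\), so it fixes a point there. Passing to the limit proves (ii).
\end{proof}

\section{Proof of the theorem}
\label{sec:proof}

By a \emph{branch} of a reduced variety at a point we mean an irreducible component of the spectrum of the complete local ring. Branches correspond bijectively to the points of the normalisation above the given point.

\subsection{Degenerating the leaves}

For a leaf \(\cL\) of \(X_c\) of dimension \(2d\), let \(\cW_\cL\) be the closure of \(\cL\times\Gm\) in \(\cX\). It is an irreducible \(\Gm\)-stable Poisson subvariety of dimension \(2d+1\). Let \(\cD_d\) be the union of the \(\cW_\cL\) over all leaves of dimension \(2d\). For a parabolic subgroup \(P=G_b\), define \(\cD'_d\subset\cX_c(V,P)\) in the same way.

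\begin{lemma}
\label{lem:rank}
For all \(d\), a chart at \(b\) identifies the formal neighbourhood of \(b\) in \(\cD'_d\) with that of \(\bar b\) in \(\cD_d\).
\end{lemma}
\begin{proof}
Consider the reduced locus in \(\cX\) where the bracket has rank at most \(2d\). Its ideal is the radical of the ideal generated by the determinants \(\det(\{f_i,g_j\})\) of size \(2d+1\). This construction commutes with completion, so the locus is respected by charts.

The locus meets each fibre of \(u\) in the finite union of the leaves of dimension at most \(2d\). Hence \(\cD_d\) is the union of its components of dimension \(2d+1\), and likewise for \(\cD'_d\). The claim follows, as every branch of an irreducible variety has the dimension of that variety.
\end{proof}

For \(p\in C_P\), let \(\ell_p\) be the closure of \(\{p\}\times\Gm\) in \(\cX_c(V_P,P)\). Since the grading is non-negative and \(\deg u=1\), the orbit map of \(p\) extends to a section of \(u\) through the vertex. Its image is \(\ell_p\), so \(u\colon\ell_p\to\mathbb A^1\) is an isomorphism. If \(\dim V^P=2d\), then
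\begin{equation}
\label{eq:branches}
\cD'_d=\bigcup_{p\in C_P}V^P\times\ell_p.
\end{equation}

\subsection{The special fibre in codimension one}

Let \(\nu\colon\cY_d\to\cD_d\) be the normalisation, and let \(Y_d\subset\cY_d\) be the subscheme \(u=0\). The \(\Gm\)-action lifts to \(\cY_d\), and so does the bracket \cite{Kal09}. The image of \(Y_d\) lies in the union of the leaves of \(V/G\) of dimension at most \(2d\). In particular, \(\nu^{-1}(S_P)\) is open in \(Y_d\) when \(\dim V^P=2d\).

\begin{proposition}
\label{prop:local}
Let \(P\) be a parabolic subgroup with \(\dim V^P=2d\).
\begin{enumerate}[(i)]
\item At every point of \(\nu^{-1}(S_P)\), the map \(u\colon\cY_d\to\mathbb A^1\) is smooth and the bracket on \(Y_d\) is non-degenerate.
\item The open subscheme \(\nu^{-1}(S_P)\) of \(Y_d\) is isomorphic over \(S_P\) to the quotient \((V^P_\reg\times C_P)/N_G(P)\).
\end{enumerate}
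\end{proposition}
\begin{proof}
Let \(b\in V^P_\reg\) and choose a chart \(\theta\) at \(b\). By Lemma~\ref{lem:rank} and \eqref{eq:branches}, the branches of \(\cD_d\) at \(\bar b\) are the images of the germs of \(V^P\times\ell_p\) for \(p\in C_P\). These are smooth, so they are the formal neighbourhoods in \(\cY_d\) of the points above \(\bar b\). This proves (i). Setting \(u=0\), we also see that \(\nu^{-1}(S_P)\to S_P\) is finite and \'etale.

For \(y\in\nu^{-1}(\bar b)\), let \(\beta(b,y)\in C_P\) be the label of its branch. The group \(\cU\) permutes the finitely many branches of \(\cD'_d\) at \(b\). By Lemma~\ref{lem:unip}(i), the label is therefore independent of \(\theta\). We obtain a map
\[\beta\colon T:=V^P_\reg\times_{S_P}\nu^{-1}(S_P)\longrightarrow C_P,\]
which is bijective on every fibre of the covering \(T\to V^P_\reg\).

We claim that \(\beta\) is locally constant in the analytic topology. Take \(f_0\in\C[V]^G\) and lift it to functions \(f\) on \(\cX\) and \(f'\) on \(\cX_c(V,P)\). Let \(\phi\), \(\phi'\) and \(\tilde\phi\) be the local analytic Hamiltonian flows of \(f\), \(f'\) and \(\nu^*f\) at the same small time. They preserve \(u\) and the brackets. We have \(\nu\tilde\phi=\phi\nu\), and \(\pi\phi'=\phi\pi\) on the special fibre. Thus \(\phi\circ\theta\circ\phi'^{-1}\) is a chart at \(\phi'(b)\in V^P_\reg\). Since \(\phi'\) preserves each Poisson subvariety \(V^P\times\ell_p\), we get
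\[\beta\big(\phi'(b),\tilde\phi(y)\big)=\beta(b,y).\]
The Hamiltonian vector fields of the functions \(f_0\) span the tangent space of the leaf \(S_P\) at \(\bar b\). So these flows reach every point of \(T\) near \((b,y)\), and the claim follows.

Hence \((b,y)\mapsto(b,\beta(b,y))\) is an isomorphism of varieties \(T\cong V^P_\reg\times C_P\). If \(n\in N_G(P)\), then \(\theta\circ n^{-1}\) is a chart at \(nb\), so \(\beta(nb,y)=n\beta(b,y)\). Taking the quotient by \(N_G(P)\) gives (ii).
\end{proof}

The scheme \(Y_d\) has pure dimension \(2d\), and \(\nu\) is finite. As leaves have even dimension, the open sets in Proposition~\ref{prop:local} cover \(Y_d\) up to a closed subset of codimension at least two. So the irreducible components of \(Y_d\) correspond to the conjugacy classes of cuspidal pairs \((P,p)\) with \(\dim V^P=2d\).

The component belonging to \((P,p)\) is finite over \(\overline{S_P}\), and its function field is \(\C(V^P)^N\) with \(N=N_G(P,p)/P\). Its normalisation is therefore \(V^P/N\).

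\subsection{Normality of the special fibre}

The variety \(\cY_d\) is the disjoint union of the normalisations \(\cY_\cL\) of the \(\cW_\cL\). Put \(Y_\cL=Y_d\cap\cY_\cL\).

\begin{proposition}
\label{prop:normal}
The scheme \(Y_\cL\) is normal and irreducible.
\end{proposition}
\begin{proof}
As a Cartier divisor in a normal variety, \(Y_\cL\) has no embedded points. It is generically reduced by Proposition~\ref{prop:local}(i), hence reduced.

Let \(\cY^\circ\subset\cY_\cL\) be the preimage of the open subset of \(\cW_\cL\) where the bracket has rank \(2d\). It consists of \(\cL\times\Gm\) and of the points above the leaves \(S_P\) of dimension \(2d\). Its complement meets every fibre of \(u\) in dimension at most \(2d-2\), so it has codimension at least two in \(\cY_\cL\).

By Proposition~\ref{prop:local}(i), the map \(\cY^\circ\to\mathbb A^1\) is smooth and the bracket is inverse to a relative symplectic form \(\Omega\). Then \(du\wedge\Omega^d\) is a nowhere vanishing form of top degree on \(\cY^\circ\). Thus the canonical class of \(\cY_\cL\) is trivial, and \(K_{\cY_\cL}+Y_\cL\) is Cartier.

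We have seen that the normalisation of \(Y_\cL\) is a disjoint union of quotients \(V^P/N\). So Theorem~\ref{thm:adj} applies, and \(Y_\cL\) is normal.

Finally, \(\C[\cY_\cL]\) is a graded domain which is finite over \(\C[\cW_\cL]\). It is therefore non-negatively graded, with degree zero part \(\C\). Hence \(Y_\cL\) is non-empty and connected, and being normal it is irreducible.
\end{proof}

Sending \(\cL\) to \(Y_\cL\) is thus a bijection from the leaves of dimension \(2d\) to the components of \(Y_d\). This gives the labelling of the leaves by cuspidal pairs that we use. Explicitly, \(\cL\) has label \((P,p)\) if a chart at \(b\in V^P_\reg\) sends \(V^P\times\ell_p\) to a branch of \(\cW_\cL\).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:normal}, we have \(Y_\cL\cong V^P/N\) over \(\overline{S_P}\). Derivations extend uniquely to finite field extensions in characteristic zero. Applying this to the grading derivation and to each argument of the bracket, we see that the isomorphism is graded and Poisson.

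Now Theorem~\ref{thm:def} gives \(\cY_\cL\cong\cX_{c'}(V^P,N)\) for some \(c'\). Over \(u\neq0\), the variety \(\cY_\cL\) is the normalisation of \(\overline\cL\times\Gm\). So its fibre at \(u=1\) is the normalisation of \(\overline\cL\).
\end{proof}

We write \(\iota\colon X_{c'}(V^P,N)\to X_c(V,G)\) for the resulting map. The proof gives the following additional information.

\begin{corollary}
\label{cor:gr}
The map \(\iota^*\) is filtered, and \(\gr\iota^*\) is the restriction map \(\C[V]^G\to\C[V^P]^N\). If this restriction map is surjective, then \(\cW_\cL\cong\cX_{c'}(V^P,N)\) and \(\overline\cL\) is normal.
\end{corollary}
\begin{proof}
The graded map \(\C[\cX]\to\C[\cY_\cL]\) specialises to \(\iota^*\) at \(u=1\) and to restriction at \(u=0\). The second claim follows from the graded Nakayama lemma.
\end{proof}

\section{Applications}

\subsection{Groups preserving a Lagrangian}

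Let \(G\leq\GL(\h)\) be finite and \(V=\h\oplus\h^*\). Then \(H_{0,c}\) has a grading by \emph{weight}, with \(\h^*\) in weight \(1\) and \(\h\) in weight \(-1\). This defines the action of \(\C^\times\). Take dual bases \(x_i\in\h^*\) and \(y_i\in\h\), with the convention \(\omega(y_i,x_j)=\delta_{ij}\). The Euler element
\[\eu=\sum_ix_iy_i+\kappa,\qquad\kappa=\sum_s\frac{c(s)}{1-\det_{\h^*}(s)}\,s,\]
satisfies \([\eu,x_i]=tx_i\) and \([\eu,y_i]=-ty_i\) in \(H_{t,c}\). So it lies in \(F_2Z_c\), and \(\{\eu,-\}\) is multiplication by the weight. The centre also contains \(\C[\h]^G\) and \(\C[\h^*]^G\).

\begin{corollary}
\label{cor:equiv}
In this situation \(\iota\) can be chosen \(\C^\times\)-equivariant. Then \(\iota^*\eu\) differs from the Euler element \(\eu'\) of \(N\) by a constant, and \(\iota^*\) is given by restriction on \(\C[\h]^G\) and on \(\C[\h^*]^G\).
\end{corollary}
\begin{proof}
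By Corollary~\ref{cor:gr}, the difference \(\iota^*\eu-\eu'\) lies in \(F_1Z_{c'}\). It is thus an affine function on the factor \((V^P)^N\) of \(X_{c'}(V^P,N)\). On this factor \(\eu'\) is a non-degenerate quadratic form. Completing the square, we can make the difference constant by a translation, which does not affect Corollary~\ref{cor:gr}. As \(\iota^*\) is Poisson, it now preserves weights.

Let \(f\in\C[\h]^G\) be homogeneous of degree \(k\). Then \(\iota^*f-f|_{\h^P}\) has weight \(k\) and lies in \(F_{k-1}Z_{c'}\), so it is zero. The same argument applies to \(\C[\h^*]^G\).
\end{proof}

\subsection{Components of the singular locus}

Combining the above with the main theorem of \cite{BST23}, we can describe the singular locus at any parameter.

\begin{corollary}
\label{cor:sing}
Let \(G\) be a symplectic reflection group. The closure of the leaf labelled by \((P,p)\) is a component of the singular locus of \(X_c(V,G)\) if and only if \(p\) is an isolated singular point of \(X_c(V_P,P)\). In this case \(P\) is a symplectically irreducible symplectic reflection group on \(V_P\). The normalisation of every component is a Calogero--Moser variety.
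\end{corollary}
\begin{proof}
The singular locus is the union of the leaves that are not open \cite[Theorem 7.8]{BG03}. Let \(\cL\) be such a leaf, of dimension \(2d\). Its closure fails to be a component exactly when \(\cW_\cL\subset\cD_k\) for some \(k\) with \(2d<2k<\dim V\). By Lemma~\ref{lem:rank}, this inclusion is equivalent to \(V^P\times\ell_p\subset\cD'_k\). So it holds for some such \(k\) exactly when the singular point \(p\) is not isolated.

By \cite[Theorem 1.1]{BST23}, the group \(P\) is generated by symplectic reflections. Hence \(P\) and \(X_c(V_P,P)\) are products over the symplectically irreducible factors. Every coordinate of \(p\) is a singular point of its factor, so \(p\) can be isolated only if there is one factor. The last claim is Theorem~\ref{thm:main}.
\end{proof}

For \(c=0\), an isolated singularity forces \(\dim V_P=2\). This is the purity statement \cite[Corollary 4.3]{BST23}.

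\section{Fixed points}

Let \(\Gamma\leq\Sp(V)\) be finite, let \(G\) be a normal subgroup, and let \(c\) be a \(\Gamma\)-invariant parameter for \(G\). We extend \(c\) by zero to \(\Gamma\). The spherical subalgebra \(eH_{t,c}e\) for \(\Gamma\) is the algebra of \(\Gamma\)-invariants in the one for \(G\). Therefore
\[\cX_c(V,\Gamma)=\cX_c(V,G)/\Gamma.\]

Fixed loci are given their reduced structure. By averaging, \(\cX_c(V,G)^\Gamma\) embeds as a closed subvariety of this quotient. It is a Poisson subvariety, since the flow of an invariant function preserves fixed points. As in \cite{Bon23}, this defines the Poisson structure on the fixed locus. In particular, the leaves of \(X_c(V,G)^\Gamma\) are among those of \(X_c(V,\Gamma)\).

\begin{theorem}
\label{thm:fixgen}
The leaves of \(X_c(V,G)^\Gamma\) correspond to the \(G\)-classes of pairs \((\tP,p)\), where
\begin{enumerate}[(i)]
\item \(\tP\) is a parabolic subgroup of \(\Gamma\) with \(G\tP=\Gamma\), and
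\item \(p\) is a zero-dimensional leaf of \(X_c(V_P,P)^{\tP}\), for \(P=G\cap\tP\).
\end{enumerate}
The normalisation of the closure of the leaf is Poisson isomorphic to \(X_{c'}(V^{\tP},N)\) for some \(c'\), where \(N=N_G(\tP,p)/P\).
\end{theorem}
\begin{proof}
Let \(\cL\) be the leaf of \(X_c(V,\Gamma)\) labelled by \((\tP,p)\), and let \(b\in V^{\tP}_\reg\). We have to decide when \(\cW_\cL\) lies in \(\cX_c(V,G)^\Gamma\). If it does, then the orbit \(Gb\) is \(\Gamma\)-stable, which means that \(G\tP=\Gamma\).

Assume this, so that \(\tP/P\cong\Gamma/G\). By Lemma~\ref{lem:unip}(ii), there is a \(\tP\)-equivariant chart for \(G\) at \(b\). It descends to a chart for \(\Gamma\), which matches \(\cX_c(V,G)^\Gamma\) with
\[\cX_c(V,P)^{\tP}=V^{\tP}\times\cX_c(V_P,P)^{\tP}.\]
The irreducible variety \(\cW_\cL\) lies in the fixed locus if and only if its branch \(V^{\tP}\times\ell_p\) does. This happens exactly when \(p\) belongs to the Poisson subvariety \(X_c(V_P,P)^{\tP}\) of \(X_c(V_{\tP},\tP)\).

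As \(\tP\) fixes the pair and \(\Gamma=G\tP\), its classes under \(\Gamma\) and \(G\) coincide. For the same reason \(N_\Gamma(\tP,p)/\tP\cong N_G(\tP,p)/P\). Now apply Theorem~\ref{thm:main} to \(\Gamma\).
\end{proof}

To specialise to reflection groups we use a theorem of Springer \cite[Sections 3 and 6]{Spr74}. It says that if an element \(\tau\) of finite order normalises a complex reflection group \(W\), then the maximal members of the family of subspaces \(\h^{w\tau}\), \(w\in W\), form a single \(W\)-orbit.

\begin{corollary}[{= Theorem~\ref{thm:fix}}]
\label{cor:fix}
The leaves of \(X_c(V,W)^\tau\) correspond to the \(W_\tau\)-orbits of \(\tau\)-cuspidal pairs. The normalisation of the closure of each leaf is \(\C^\times\)-equivariantly Poisson isomorphic to \(X_{c'}(E\oplus E^*,N)\) for some \(c'\).
\end{corollary}
\begin{proof}
Put \(\Gamma=\langle W,\tau\rangle\). An invariant Hermitian form shows that \(\Gamma\) has the same parabolic subgroups on \(V\) as on \(\h\). A parabolic subgroup \(\tP\) with \(W\tP=\Gamma\) contains some \(w\tau\). By Springer's theorem, we may conjugate so that \(\h^{\tP}\subset\h^\tau\), that is, \(\tau\in\tP\). Then \(\tP=P\langle\tau\rangle\) and \(\h^{\tP}=E\). The pairs of Theorem~\ref{thm:fixgen} with \(\tau\in\tP\) are thus precisely the \(\tau\)-cuspidal pairs. They are permuted by \(W_\tau\), because the pointwise stabilizer of \(\h^\tau\) lies in each \(P\).

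Suppose that \(w\in W\) conjugates \(P\langle\tau\rangle\) to another such subgroup \(P'\langle\tau\rangle\). Then \(w\tau w^{-1}\in P'\tau\). So \(w\h^\tau\) and \(\h^\tau\) are both maximal fixed spaces for the coset \(P'\tau\). By Steinberg's Theorem \cite[Theorem 1.5]{Ste64}, the group \(P'\) is a reflection group, and we may apply Springer's theorem to it. Hence some element of \(P'w\) stabilizes \(\h^\tau\).

It follows that \(W\) and \(W_\tau\) give the same classes of pairs, and that the stabilizers of a pair in these two groups induce the same group on \(E\). The claim now follows from Theorem~\ref{thm:fixgen} and Corollary~\ref{cor:equiv}.
\end{proof}

\section{Regular automorphisms}
\label{sec:reg}

Let \(W\) be a complex reflection group and let \(\tau\) be regular. By \cite[Sections 4 and 6]{Spr74}, the group \(W_\tau\) is the centraliser of \(\tau\) in \(W\) and acts on \(\h^\tau\) as a reflection group. Moreover, the restriction map \(\C[\h]^W\to\C[\h^\tau]^{W_\tau}\) is surjective. The same holds for \(\h^*\).

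Put \(B=\C[\h]^W\otimes\C[\h^*]^W\), and let \(B'\) be the corresponding algebra for \(W_\tau\). So \(B'\) is a quotient of \(B\). The algebra \(Z_c\) is free of rank \(|W|\) over \(B\) \cite[Proposition 4.15]{EG02}. The points of \(\bar Z=Z_c/B_+Z_c\) are the \(\C^\times\)-fixed points of \(X_c\). We write \(\bar Z_q\) for the local factor at \(q\).

Let \(A\) and \(A^*\) be the coinvariant algebras of \(\C[\h]\) and \(\C[\h^*]\), and put \(\bar H=H_{0,c}/B_+H_{0,c}\). A \(W\)-module \(M\), with \(\h\) acting by zero, induces the baby Verma module \(\Delta(M)=A\otimes M\) over \(\bar H\). For irreducible \(\chi\), the module \(\Delta(\chi)\) is indecomposable \cite{Gor03}. Its support is the point \(q_\chi\). In particular,
\[\eu(q_\chi)=\kappa_\chi:=\chi(\kappa)/\chi(1).\]

\begin{lemma}
\label{lem:trace}
If \(q\) is fixed by \(\tau\), then \(\Tr(\tau\mid\bar Z_q)=\sum_{q_\chi=q}m_\chi\).
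\end{lemma}
\begin{proof}
Filter \(\bar He=A\otimes A^*\) by the submodules \(A\otimes A^*_{\geq j}\). They are \(\tau\)-stable, and the associated graded module is \(\Delta(A^*)\). As \(\bar Z\cong e\bar He\), we obtain an isomorphism of \(\langle\tau\rangle\)-modules
\[\bar Z_q\cong\bigoplus_{q_\chi=q}(A\otimes A^*_\chi)^W,\]
where \(A^*_\chi\) is the isotypic component.

Take \(v\in\h^\tau\) with trivial stabilizer. Then \(A\) is the associated graded of the algebra of functions on \(Wv\). Hence \(A\cong\C W\), with \(W\) acting by left multiplication and \(\tau\) by conjugation. The same holds for \(A^*\). So \(\bar Z_q\) is isomorphic to the sum of the matrix blocks of \(\C W\) with \(q_\chi=q\), on which \(\tau\) acts by conjugation. A stable block contributes \(|\tilde\chi(\tau)|^2\) to the trace, and the others contribute nothing.
\end{proof}

\begin{theorem}[{= Theorem~\ref{thm:regintro}}]
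\label{thm:reg}
For every \(\C^\times\)-fixed point \(q\) of \(X_c(V,W)^\tau\), we have \(\sum_{q_\chi=q}m_\chi=\sum_{\iota(q_\psi)=q}\psi(1)^2\).
\end{theorem}
\begin{proof}
The algebra \(R=Z_c\otimes_BB'\) is free over \(B'\), and \(\tau\) acts on it \(B'\)-linearly. The map \(\iota^*\) factors through averaging over \(\langle\tau\rangle\). So by Corollary~\ref{cor:equiv} it induces a homomorphism of \(B'\)-algebras \(R\to Z_{c'}\). We claim that
\begin{equation}
\label{eq:trace}
\Tr_{R/B'}(\tau\circ f)=\Tr_{Z_{c'}/B'}(\iota^*f)\qquad\text{for all }f\in Z_c.
\end{equation}

The algebra \(\C[\cX]\) is graded free over \(B[u]\), and its discriminant is homogeneous. The image of the discriminant in \(B'[u]\) is non-zero at \(u=0\), because \(\h^\tau\) and \((\h^*)^\tau\) contain vectors with trivial stabilizer. By homogeneity it is non-zero at \(u=1\). Hence the fibre of \(X_c\) over a general point of \(\Spec B'\) is reduced. At such a point, the left side of \eqref{eq:trace} is the sum of the values of \(f\) at the \(\tau\)-fixed points of the fibre.

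All leaves of \(X_c^\tau\), except the one with \(P=1\), have dimension less than \(\dim B'\). Over that leaf \(\iota\) is an isomorphism. So for a general point of \(\Spec B'\), the map \(\iota\) identifies the fibre of \(X_{c'}\) with the \(\tau\)-fixed points in the fibre of \(X_c\). This proves \eqref{eq:trace}.

Now evaluate \eqref{eq:trace} at the origin. If \(q\) is \(\tau\)-fixed, then \(\tau\circ(f-f(q))\) is nilpotent on \(\bar Z_q\). Applying Lemma~\ref{lem:trace} to \((W,\tau)\) and to \((W_\tau,1)\), we find
\[\sum_\chi m_\chi f(q_\chi)=\sum_\psi\psi(1)^2f(\iota(q_\psi)).\]
Since \(f\) is arbitrary, the identity follows.
\end{proof}

The map \(\iota\) is finite and equivariant, so any preimage of \(q\) is one of the points \(q_\psi\). This gives the last assertion of Theorem~\ref{thm:regintro}.

\section{Explicit results}

We first recall the case of the cyclic group \(\mu_m\leq\GL_1(\C)\). Put \(x=x_1^m\), \(y=y_1^m\) and \(z=\eu\). From \(x_1y_1=z-\kappa\) one obtains the well-known equation
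\begin{equation}
\label{eq:cyclic}
xy=f(z,u):=\prod_\psi(z-u^2\kappa_\psi)
\end{equation}
for \(\cX_c(\C^2,\mu_m)\), where \(\psi\) runs over the characters of \(\mu_m\). The bracket is given by \(\{z,x\}=mx\), \(\{z,y\}=-my\) and \(\{x,y\}=-m\,\partial f/\partial z\). The numbers \(\kappa_\psi\) have sum zero and determine the parameter. We call them its \emph{roots}.

\subsection{An example: the group \(G(2,2,4)\)}
\label{subsec:ex}

We show that the group \(N\) in Theorem~\ref{thm:fix} depends on \(p\). Let \(W=G(2,2,4)\) be the Weyl group of type \(D_4\), let \(c\neq0\), and put
\[J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\tau=i\,(I_2\oplus J),\qquad n=\operatorname{diag}(1,-1)\oplus J\in W.\]
The space \(\h^\tau\) is spanned by \(v=(0,0,1,i)\), and its dimension is maximal in the coset. The stabilizer of \(v\) is \(P=G(2,2,2)\cong\mu_2\times\mu_2\). As \(nv=-iv\), the group \(W_\tau\cong\mu_4\) is generated by the image of \(n\).

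The variety \(X_c(V_P,P)\) is the product of two copies of the surface \(xy=z^2-c^2/4\). On each copy \(\tau\) acts by \((x,y,z)\mapsto(-x,-y,z)\), with fixed points \(p_\pm=(0,0,\pm c/2)\). The element \(n\) exchanges the two copies. So \(X_c(V,W)^\tau\) has three leaves of dimension two:
\[\begin{array}{c|ccc}
p&(p_+,p_+)&(p_-,p_-)&(p_+,p_-)\\
\hline
N&\mu_4&\mu_4&\mu_2
\end{array}\]
The element \(i\in\C^\times\) acts non-trivially on the third leaf, but trivially on every Calogero--Moser variety of \(\mu_4\). Hence \(N\) cannot be replaced by the group induced by the whole normaliser of \(P\).

\subsection{The parameter of a regular automorphism}

Let \(\tau\) be regular and let \(L\subset\h^\tau\) be a reflecting hyperplane of \(W_\tau\), with pointwise stabilizer \(\mu_m\leq W_\tau\). Let \(Q\) be the pointwise stabilizer of \(L\) in \(W\). It is a \(\tau\)-stable parabolic subgroup, hence a reflection group by Steinberg's Theorem.

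The space \((\h^Q)^\tau\) contains \(L\) but no vector with trivial stabilizer, so it equals \(L\). Thus \(\tau\) is regular for \(Q\) acting on the complement \(\h_Q\) of \(\h^Q\), with \(\dim\h_Q^\tau=1\) and \(Q_\tau=\mu_m\). For an irreducible character \(\chi\) of \(Q\), we define \(\kappa_\chi\) and \(m_\chi\) with respect to \((Q,\tau)\).

\begin{theorem}
\label{thm:param}
Up to a common translation, the roots of \(c'|_{\mu_m}\) form the multiset in which a number \(a\) has multiplicity \(\sum_{\kappa_\chi=a}m_\chi\). Here \(\chi\) runs over the irreducible characters of \(Q\).
\end{theorem}

Since the roots have sum zero, this determines \(c'\) up to the order of the roots at each hyperplane. The proof needs a standard rigidity property of Kleinian deformations, which we include for completeness.

\begin{lemma}
\label{lem:rigid}
Let \(U\) be a symplectic vector space and let \(f_1,f_2\) be as in \eqref{eq:cyclic}. Let \(R_j\) be the complete local ring at the origin of \(U\times\{xy=f_j\}\). If there is a Poisson \(\C[[u]]\)-isomorphism \(\alpha\colon R_1\to R_2\) which is the identity modulo \(u\), then \(f_1=f_2\).
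\end{lemma}
\begin{proof}
Put \(R_0=R_j/(u)\). Suppose that \(f_1\equiv f_2\) and \(\alpha\equiv\mathrm{id}\) modulo \(u^k\), as is true for \(k=1\). Write \(f_1-f_2\equiv u^kg(z)\) modulo \(u^{k+1}\), where \(\deg g\leq m-2\). Applying \(\alpha\) to the relation \(xy=f_1\) shows that \(g\) lies in the ideal \((x,y,z^{m-1})\) of \(R_0\). Hence \(g=0\).

Modulo \(u^{k+1}\), the two Poisson algebras now coincide, and \(\alpha=\mathrm{id}+u^k\xi\) for a Poisson derivation \(\xi\) of \(R_0\). The quotient of \(U\times\C^2\) by \(\mu_m\) is \'etale in codimension one, so \(\xi\) lifts to an invariant formal symplectic vector field. By the Poincar\'e lemma and averaging, \(\xi=\{h,-\}\) for some \(h\in R_0\). Lift \(h\) to \(R_2\) and compose \(\alpha\) with \(\exp(-u^k\{h,-\})\). The hypothesis then holds for \(k+1\), and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
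Consider first \(Q\) acting on \(V_Q\). The restriction map \(\C[V_Q]^{Q\langle\tau\rangle}\to\C[V_Q^\tau]^{\mu_m}\) is surjective. Indeed, its image contains \(x\) and \(y\) by Springer's results, and \(z\) is the restriction of \(\sum x_iy_i\). By Corollary~\ref{cor:gr}, the component of maximal dimension of \(\cX_c(V_Q,Q)^\tau\) is a normal hypersurface \(xy=f_2\) as in \eqref{eq:cyclic}. By Corollary~\ref{cor:equiv} and Theorem~\ref{thm:reg}, its roots form the stated multiset up to translation.

Let \(xy=f_1\) be the equation for \(c'|_{\mu_m}\), and put \(U=(V^Q)^\tau\). Take a general point \(b\in L\subset V\). Its stabilizers in \(W\) and \(W_\tau\) are \(Q\) and \(\mu_m\). A \(\tau\)-equivariant chart at \(b\) identifies the component of maximal dimension of \(\cX_c(V,W)^\tau\), formally at \(\bar b\), with \(U\times\{xy=f_2\}\). So this component is normal at \(\bar b\), and agrees there with its normalisation \(\cX_{c'}(V^\tau,W_\tau)\).

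A chart for \(W_\tau\) at \(b\) identifies the latter formally with \(U\times\{xy=f_1\}\). Modulo \(u\), all these identifications are induced by the inclusion \(V^\tau\subset V\), so their composite is the identity. After translating \(b\) to the origin of \(U\), Lemma~\ref{lem:rigid} gives \(f_1=f_2\).
\end{proof}

For instance, let \(W\) be dihedral of order \(2m\geq6\) and let \(c\neq0\) be constant. Take \(\tau=\zeta^{-1}w\), where \(w\) is a Coxeter element with eigenvalue \(\zeta\), so that \(Q=W\) and \(m_\chi=|\chi(w)|^2\). We have \(\kappa_\chi=\pm mc/2\) for the trivial and sign characters, and \(\kappa_\chi=0\) otherwise. As \(\sum_\chi m_\chi=m\), the component of maximal dimension is the surface
\[xy=z^{m-2}\big(z^2-m^2c^2/4\big).\]

\end{document}
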